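\documentclass[abstract,10pt]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{mathtools,amssymb,amsthm,booktabs,paralist,fullpage}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\setkomafont{paragraph}{\normalfont\itshape}
\setkomafont{subsection}{\normalfont\itshape}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\EP}{\textsc{Edge Planarization}}
\newcommand{\Q}{\mathcal Q}
\DeclareMathOperator{\sk}{sk}

\title{A randomized polynomial kernel for the edge planarization problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a graph~$G$ and an integer~$k$, the \EP{} problem asks whether $G$ can be made planar by deleting at most $k$~edges. It is fixed-parameter tractable with respect to~$k$, but the existence of a polynomial kernel has been open. We give a randomized polynomial-time algorithm that reduces every instance to one of size~$k^{O(1)}$ with the same parameter. The main ingredient is a sparsifier for planar graphs with terminals that preserves the optimum, up to~$k$, whatever graph is attached to the terminals.
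\end{abstract}

\paragraph{Keywords:} problem kernelization $\cdot$ maximum planar subgraph $\cdot$ skewness $\cdot$ sparsification $\cdot$ Hanani--Tutte theorem

\section{Introduction}

The least number of edges whose deletion makes a graph planar, its \emph{skewness}, is a classical measure of nonplanarity. Finding such edges is also the first step of the planarization method in graph drawing. We study the corresponding NP-hard~\cite{Yan78} decision problem.

\begin{problem}[\EP]\leavevmode\\
\emph{Instance:} A simple undirected graph~$G$ and an integer~$k$.\\
\emph{Question:} Is there a set~$S$ of at most $k$~edges such that $G-S$ is planar?
\end{problem}

\noindent
The problem is solvable in linear time for each fixed~$k$~\cite{KR07}. Whether it has a problem kernel of size polynomial in~$k$ is one of the open cases in the kernelization of edge modification problems~\cite{CDFG23}.

\paragraph{Data reduction by way of weights.}
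Our use of weights resembles that in the kernels of van Bevern, Fluschnik, and Tsidulko~\cite{BFT20} for short secluded paths. They kernelize an unweighted problem by passing through a weighted one. They distinguish a few vertices and replace the paths between them by their lengths. They use prohibitive weights for objects that must stay in the graph but must not be used. Finally, they remove the weights. We apply similar steps to networks in the planar dual. In their setting, a feedback set supplies the distinguished vertices. In ours, finding them is the main task.

\begin{table}[t]
\centering
\caption{Our results. Here, $q$ is the number of terminals and $n$ is the input size. All algorithms are randomized.}
\label{tab}
\begin{tabular}{lll}
\toprule
input & output & \\
\midrule
planar, terminals on one face & equivalent graph of size $(k+q+\log n)^{O(1)}$ & Theorem~\ref{thm:disc}\\
planar, arbitrary terminals & equivalent graph of size $(k+q+\log n)^{O(1)}$ & Proposition~\ref{prop:planar}\\
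any graph & problem kernel of size $k^{O(1)}$ & Theorem~\ref{thm:main}\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Our contributions}

We show that \EP{} has a randomized polynomial kernel. Table~\ref{tab} lists the results.

In Section~\ref{sec:net}, we describe solutions inside a disc by networks of curves along which the disc is cut. The curves cross deleted edges, but they may also pass through vertices, called \emph{hinges}, around which parts of the graph are flipped. We prove that a network remains valid when its curves are rerouted, even if they then cross.

In Section~\ref{sec:disc}, we sparsify graphs in a disc. Every complicated part of an optimal network sends out many paths that cannot be connected cheaply. A random process finds polynomially many nodes hitting all such parts. Between these nodes, an optimal network is described by a constant number of lengths.

In Section~\ref{sec:general}, we cut an arbitrary instance into few discs and obtain the kernel.

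\subsection{Related work}

The closest work is the $510$-approximate polynomial kernel of Jansen and W{\l}odarczyk~\cite{JW22} for planarization by \emph{vertex} deletion. They reduce to planar pieces with terminals on one face and point out that one must preserve near-separators as well as separators. Section~\ref{sec:general} follows their outline and uses irrelevance arguments going back to Marx and Schlotter~\cite{MS12}. With vertex deletions, a near-separator can be completed to a separator at constant cost. With edge deletions, this can be arbitrarily expensive. We know of no previous polynomial kernel for \EP, exact or approximate.

Pilipczuk et al.~\cite{PPSL18} sparsify plane graphs while preserving optimal Steiner trees between boundary vertices. This corresponds to networks without hinges and yields kernels for planar cut problems~\cite{PPSL18,JPL19}. Fomin et al.~\cite{FLMS12} give polynomial kernels for vertex deletion to minor-closed classes of bounded treewidth. In contrast to our result, \textsc{Crossing Number} has no polynomial kernel unless $\text{coNP}\subseteq\text{NP/poly}$~\cite{HD16}.

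Lemma~\ref{lem:transfer} uses the idea of homological minors due to Wagner~\cite{Wag11}. Paying for random guesses with a potential, as in Lemma~\ref{lem:process}, is familiar from pattern covering~\cite{FLM+16}.

\section{Preliminaries}

\subsection{Graph theory}

Graphs may have parallel edges, and loops are discarded. Drawings are piecewise linear. The \emph{rotation} at a vertex is the cyclic order of its edges, and a \emph{corner} is the angle between two consecutive ones.

A \emph{bridge} of a subgraph~$C$ is an edge outside~$C$ with both ends in~$C$, or a component of~$G-V(C)$ together with its edges to~$C$. Its vertices in~$C$ are its \emph{attachments}. Two bridges of a cycle~$C$, each with at least two attachments, \emph{overlap} unless the attachments of one lie on a subpath between consecutive attachments of the other. Bridges drawn on the same side of~$C$ do not overlap. Conversely, a bridge that has a plane drawing on one side of~$C$ can be inserted there, with the same rotations, whenever it overlaps no bridge already present~\cite{MT01}.

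We use the following known results.
\begin{compactenum}[(F1)]
\item Given a planar graph and~$t$, one can find in polynomial time a $t\times t$ wall or a tree decomposition of width~$O(t)$~\cite{RST94,GT12}. If all vertices have distance at most~$r$ from the outer face, one can find a tree decomposition of width~$O(r)$~\cite{RS84}.
\item For every~$d$ there is an~$s$ such that the following holds for every~$j$. Given a sufficiently large vertex set in a planar graph, one can delete at most~$s$ vertices from the graph so that $j$~remaining vertices of the set have pairwise distance greater than~$d$~\cite[Chapter~8]{NO12}.
\item Fix a generic drawing of a simple graph, and let $\operatorname{cr}(e,e')$ be the parity of the number of crossings of $e$ and~$e'$. The graph is planar if and only if there are values $\lambda(v,e)\in\mathbb F_2$ with $\operatorname{cr}(e,e')=\sum_{v\in e}\lambda(v,e')+\sum_{v\in e'}\lambda(v,e)$ for all disjoint edges~$e,e'$. This is the Hanani--Tutte theorem~\cite{Tut70}.
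\item If an $n$-vertex graph can be made planar by deleting $k$~vertices, then $O(k^2)$ such vertices can be found in polynomial time, with failure probability~$n^{-c}$ for any constant~$c$~\cite[Theorem~1.2]{JW22}.
\end{compactenum}

\subsection{Problem kernels and equivalence}

A \emph{randomized polynomial kernel} is a randomized polynomial-time algorithm that maps an instance with parameter~$k$ to an instance of size~$k^{O(1)}$ having, with probability at least~$2/3$, the same answer.

Let $\sk(G)$ denote the skewness of~$G$. A \emph{context} for a graph~$D$ with terminals is a graph~$H$ that shares the terminals, and nothing else, with~$D$. Two graphs $D,D'$ with the same terminals are \emph{equivalent} if
\[
\min\{\sk(H\cup D),k+1\}=\min\{\sk(H\cup D'),k+1\}\quad\text{for every context~$H$.}
\]
A \emph{disc graph} is a graph drawn in a closed disc that meets the boundary circle~$\partial$ exactly in its terminals.

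Throughout, $n\ge k\ge1$ bounds the size of the whole input and $q$ is the number of terminals. A quantity is \emph{small} if it is at most $(k+q+\log n)^{O(1)}$. \emph{With high probability} means with failure probability at most~$n^{-c}$ for a constant~$c$ of our choice.

\subsection{Basic observations}

An edge of \emph{weight}~$w$ stands for $w$~parallel edges. An edge of weight~$k+1$ is thus undeletable. Subdividing edges does not change the skewness, so weights are easily removed.

\begin{observation}\label{obs:weights}
Replacing each edge of weight~$w$ by $w$~paths of length two yields a simple graph of the same skewness.
\end{observation}

\noindent
The next observation follows by contracting the two trees.

\begin{observation}\label{obs:parallel}
Let two disjoint trees in a plane graph be joined by at least two internally disjoint paths whose interiors avoid the trees. Then two of the paths form, with the trees, a cycle enclosing the interiors of all others.
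\end{observation}

\section{Networks in a disc}\label{sec:net}

In this section, we introduce certificates for planarity and prove that they can be rerouted and simplified. Fix a disc with $q\ge2$ terminals and a context~$H$.

\begin{definition}[safe network]
A \emph{network} is a connected graph~$N\supseteq\partial$ drawn in the disc, some of whose vertices are \emph{hinges}. The hinges on~$\partial$ are exactly the terminals. A disc graph \emph{respects}~$N$ if it meets~$N$ only in vertices that are hinges. The network is \emph{safe} if $H\cup D$ is planar for every disc graph~$D$ respecting it.
\end{definition}

\noindent
Enlarging a safe network without adding hinges keeps it safe.

\subsection{Rerouting networks}

\begin{lemma}\label{lem:transfer}
Let $\pi$ be a piecewise linear map of a safe network~$N$ onto a network~$N'$. If $\pi$ fixes~$\partial$ pointwise and only hinges are mapped to hinges, then $N'$ is safe.
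\end{lemma}

\begin{proof}
Let $D'$ respect~$N'$, and view the disc as a convex polygon. Segments collapsed by~$\pi$ are mapped off~$D'$. We can therefore perturb~$\pi$ so that it collapses no segment, without changing~$\pi^{-1}(D')$. Extend~$N$ to a fine triangulation and map the new vertices to generic interior points. After subdividing, we obtain a simplicial map~$f$ between two triangulations of the disc that is injective on each triangle and has~$D'$ as a subcomplex of its target. The graph $D^*:=f^{-1}(D')$ respects~$N$, so $H\cup D^*$ is planar.

Let $\sigma$ be a vertex or edge of~$D'$ and let $\Delta\supseteq\sigma$ be a triangle. For a preimage~$\sigma^*$ of~$\sigma$, let $\mu(\sigma^*)$ be the parity of the number of preimages of~$\Delta$ containing~$\sigma^*$. This does not depend on~$\Delta$: if $\Delta$ and~$\Delta'$ share an edge containing~$\sigma$, then each preimage of that edge lies in two triangles, both mapped into~$\{\Delta,\Delta'\}$. Over~$\mathbb F_2$, put $\tau(\sigma):=\sum_{\sigma^*}\mu(\sigma^*)\sigma^*$.

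A boundary edge has exactly one preimage that lies in only one triangle, namely itself. The same count thus shows that $\tau(t)=t$ for each terminal~$t$ and that every triangle has an odd number of preimages. Hence, each $\tau(\sigma)$ has an odd number of terms. For an edge~$uv$, choosing~$\Delta\supseteq uv$ shows that the boundary of~$\tau(uv)$ is $\tau(u)+\tau(v)$. Extend~$\tau$ to~$H$ by the identity, where we may assume $H\cup D'$ to be simple.

Draw $H\cup D'$ with straight edges in general position. Draw $H\cup D^*$ likewise, with each vertex very close to its image. Let $\lambda^*$ be given by~(F3) for the second drawing, extended bilinearly. Preimages of disjoint edges $e,e'$ are disjoint, and they cross if and only if $e$ and~$e'$ do. Summing the equations of~(F3) over the odd number of pairs from $\tau(e)$ and~$\tau(e')$ gives
\[
\operatorname{cr}(e,e')=\sum_{v\in e}\lambda^*(\tau(v),\tau(e'))+\sum_{v\in e'}\lambda^*(\tau(v),\tau(e)).
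\]
By~(F3), $H\cup D'$ is planar.
\end{proof}

\subsection{Networks with few hinges}

A face of a disc graph~$D$ is \emph{outer} if it contains an arc of~$\partial$. A \emph{chord} is a path in the vertex--face incidence graph that contains at most two vertices of~$D$ and has two distinct ends, each a terminal or an outer face.

Let $U$ consist of the terminals and some vertices on chords. The network~$N(D,U)$ has hinge set~$U$. It consists of~$\partial$ and of a star in each face incident with~$U$. This star has an edge into each corner of the face at a vertex of~$U$, and an edge to a point of each boundary arc of the face.

\begin{lemma}\label{lem:few}
There is a function~$g$ such that every disc graph~$D$ has such a set~$U$ with $|U|\le g(q)$ for which $N(D,U)$ is safe whenever $H\cup D$ is planar.
\end{lemma}

\begin{proof}
Let $D_0$ consist of the terminals and all paths between them. By Menger's theorem, each bridge of~$D_0$ has at most one attachment. Every face of~$D_0$ that is not outer is bounded by a cycle. The \emph{poles} of a block of~$D_0$ are the terminals and cut vertices of~$D_0$ in it.

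Let $B$ be a block with at least three poles and let $C$ be its outer cycle. The poles have disjoint paths to terminals that otherwise avoid~$B$. So they lie on~$C$ and cut it into open \emph{segments}, which border distinct outer faces. The \emph{type} of a bridge of~$C$ in~$B$ is the set of poles and segments to which it attaches. The bridge is \emph{local} if its type is a single segment. Along a segment~$\sigma$, the nonlocal bridges of one type are consecutive among the nonlocal bridges. Indeed, two bridges attaching to~$\sigma$ and to another pole or segment~$\sigma'$ confine every nonlocal bridge between them to the type~$\{\sigma,\sigma'\}$.

Let $U$ consist of the terminals, the cut vertices in at least three blocks of~$D_0$, and the following vertices for each block~$B$ as above: its poles, and the first and last attachment of each nonlocal type on each segment. These blocks have $O(q)$~poles in total, so $|U|$ is bounded in terms of~$q$.

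A nonterminal cut vertex of~$D_0$ is incident with two outer faces and thus lies on a chord. If $u$ is the first attachment of a nonlocal bridge on~$\sigma$, then it shares an inner face of~$B$ with the preceding attachment~$u'\notin\sigma$. The vertex~$u'$ is a terminal or lies on an outer face other than that of~$\sigma$. So $u$ lies on a chord. Last attachments are symmetric.

Now let $H\cup D$ be planar. We claim that it has an embedding in which, on each component of~$D-U$, the rotations are all as in the disc or all reversed. Start with an embedding of~$H\cup D_0$ and treat the blocks~$B$ one at a time. Bridges of~$C$ outside~$B$ attach only to poles. Whether they overlap a bridge in~$B$ therefore depends only on the type of the latter. Keep their sides and rotations, and put all bridges of each nonlocal type on a side that one of them occupies. On an open subpath of~$C$ between consecutive vertices of~$U$, at most one nonlocal type attaches. Each local bridge attaches within the closure of one such subpath and overlaps nothing. Put it on the side of that type, or on the first side if there is none. Draw the bridges in~$B$ on the first side as in the disc and the others mirrored. This settles the components of~$B-U$.

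The other blocks of~$D_0$ form chains that meet the rest of~$H\cup D_0$ only in two vertices of~$U$. Redraw each chain as in the disc, along one of its paths between these two vertices. Finally, insert the bridges of~$D_0$, mirrored where necessary. This proves the claim.

Consider a face of~$N(D,U)$ with at least two corners at hinges. Each of these corners contains exactly one edge of~$D$. Consecutive ones among these edges lie on a facial walk of~$D$ with no inner vertex in~$U$. Hence, they all belong to one bridge of the edgeless graph on~$U$, and this bridge lies in the face. In the claimed embedding, contract the interior of the bridge to a vertex, subdividing it first if it is an edge. The rotation at this vertex is the order of the corners around the face, or its reverse. We can therefore replace the vertex by any graph drawn in the face. A graph drawn in any other face attaches at no more than one vertex. Thus, $N(D,U)$ is safe.
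\end{proof}

\section{Graphs with terminals on one face}\label{sec:disc}

In this section, we prove our sparsification result.

\begin{theorem}\label{thm:disc}
Given a disc graph and~$k$, one can compute in polynomial time a disc graph of small size that is equivalent to it with high probability.
\end{theorem}

\noindent
We treat components separately and delete those with at most one terminal. So let the input graph~$D$ be connected, with~$q\ge2$.

Define a plane graph~$R$ as follows. It has a \emph{vertex node} for each vertex of~$D$ and a \emph{face node} in each face. It has a \emph{radial edge} for each corner, and a \emph{dual edge} across each edge between distinct faces. The node of an outer face is placed on its boundary arc, so that $\partial$ is a cycle of radial edges.

The proof has three steps. We describe optimal solutions by subgraphs of~$R$ (Section~\ref{sec:plans}). We then find few nodes that cut these subgraphs into simple parts (Sections \ref{sec:spread} and~\ref{sec:hit}). Finally, we keep one copy of each possible part (Section~\ref{sec:gadget}).

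\subsection{Plans}\label{sec:plans}

A \emph{plan} is a safe network~$N\subseteq R$ whose hinges are its vertex nodes. Its \emph{cost} is its number of dual edges.

\begin{lemma}\label{lem:cost}
The minimum cost of a plan equals the minimum size of a set $S\subseteq E(D)$ such that $H\cup(D-S)$ is planar.
\end{lemma}

\begin{proof}
Deleting from~$D$ the edges crossed by a plan leaves a graph respecting it. Conversely, apply Lemma~\ref{lem:few} to~$D-S$. The face nodes inside a face of~$D-S$ are connected by edges dual to~$S$. Map each star into these edges, reaching hinges by radial edges, and apply Lemma~\ref{lem:transfer}.
\end{proof}

\noindent
The \emph{clusters} of a plan~$N$ are the components that remain after deleting its hinges. Contracting them gives a planar bipartite graph~$\Gamma(N)$. A \emph{chord} of~$N$ is a path in~$\Gamma(N)$ with at most two hinges and two distinct ends, each a terminal or a cluster meeting~$\partial$. A plan is \emph{tight} if it contains no plan with fewer hinges. It is \emph{optimal} if it has minimum cost, this cost is at most~$k$, and it contains no other plan.

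\begin{construction}\label{con:wheel}
To \emph{fill} a face that has $j\ge1$ corners at vertex nodes, draw in it a wheel with a rim of length~$3j$. Join every third rim vertex, called a \emph{port}, to one of these corners, in their cyclic order.
\end{construction}

\begin{lemma}\label{lem:tight}
Let $N$ be a tight plan.
\begin{compactenum}[(i)]
\item A cycle of~$N$ with $j\ge2$ hinges encloses at most $g(j)$~hinges.
\item Every nonterminal hinge lies on a chord of~$N$.
\item For any node set~$\Xi$ of~$\Gamma(N)$, the number of hinges on paths of length at most four between distinct nodes of~$\Xi$ is bounded in terms of~$|\Xi|$.
\end{compactenum}
\end{lemma}

\begin{proof}
(i) Fill the faces of~$N$ inside the cycle~$C$. This gives a disc graph~$W$ whose terminals are the hinges on~$C$. Take~$U$ from Lemma~\ref{lem:few} and replace the inside of~$C$ by~$N(W,U)$. The result is safe: the part outside~$C$ of a graph respecting it forms, with~$H$, a context whose union with~$W$ is planar.

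We map this network back into~$N$. Each face of~$W$ other than a wheel triangle contains a connected part of a cluster, into which we map its star center. Map each port to the adjacent hinge. Map the other rim vertices and the centers of triangles into the cluster across the rim. Wheel hubs lie on no chord and so are not in~$U$. Route the star edges through the clusters. By Lemma~\ref{lem:transfer}, the image is a plan in~$N$. It has at most $g(j)$~hinges inside~$C$, and it contains all hinges of~$N$ by tightness.

(ii) Take $C=\partial$ above. A nonterminal hinge is the image of some~$u\in U$ on a chord of~$W$. The two faces next to~$u$ on this chord are mapped to distinct clusters. This is clear if neither is a wheel triangle. If one is, then the chord continues through a rim vertex that is not a port, so the two clusters are those of the two ends. Hence, the image of the chord contains a chord through the hinge.

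(iii) By (i) and Observation~\ref{obs:parallel}, two nodes are joined by $O(1)$ internally disjoint paths of length at most four that have an inner hinge. Take a maximal family of such paths between nodes of~$\Xi$ whose interiors avoid~$\Xi$ and each other. Add their nodes to~$\Xi$. The enlarged set has bounded size and splits every such path between old nodes into shorter ones. After three rounds, it contains all hinges in question.
\end{proof}

\begin{lemma}\label{lem:minimal}
In an optimal plan,
\begin{compactenum}[(i)]
\item there is no leaf,
\item every cycle without edges of~$\partial$ has at least two hinges, and
\item any two hinges have $O(1)$ common adjacent clusters.
\end{compactenum}
\end{lemma}

\begin{proof}
In each case, Lemma~\ref{lem:transfer} would otherwise give a smaller plan. For~(i), fold the leaf edge onto an adjacent edge. For~(ii), map one edge onto the rest of the cycle, choosing an edge at the hinge if there is one. For~(iii), a cycle through two of the clusters encloses the others and only $O(1)$~hinges. Each of these hinges is adjacent to at most two of the clusters. If there are many clusters, then two enclosed ones are adjacent only to the two given hinges. Map one into the other.
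\end{proof}

\noindent
By Lemma~\ref{lem:tight}(ii), optimal plans stay within distance~$k+4$ of~$\partial$. We delete all other nodes of~$R$. By~(F1), $R$ then has treewidth~$O(k)$.

\subsection{Spread paths}\label{sec:spread}

We fix a sufficiently large absolute constant~$\gamma$. A \emph{dual tree} is a tree~$Y\subseteq R$ without vertex nodes, and $|Y|$ is its number of edges.

\begin{definition}[spread]
Consider paths that start in a connected subgraph~$K$ of~$R$ and are disjoint except possibly for their first nodes. A dual tree~$Y$ disjoint from~$K$ \emph{ties} a set of $\gamma$ of these paths if it meets each of them, but none within its first $|Y|/100$~edges. The paths are \emph{spread} if no $\gamma$ of them can be tied.
\end{definition}

\noindent
A tree that avoids~$K$ and meets $\gamma$ of the paths has at least $\gamma-1$~edges.

\begin{lemma}\label{lem:ropes}
For every~$j$ there is an~$h$ with the following property. If $N$ is an optimal plan and $K$ is a connected subgraph of~$N-V(\partial)$ with at least $h$~hinges, then $N$ contains $j$~spread paths from~$K$ to~$\partial$ with at most eight hinges each.
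\end{lemma}

\begin{proof}
Here, ``many'' means a number that grows without bound with~$h$. The constants hidden in~$O(1)$ depend on neither $j$ nor~$\gamma$.

\emph{Choosing the paths.}
Each hinge of~$K$ splits a chord into two halves. Take a maximal family of pairwise disjoint halves. Every other half meets this family, so the family has many members by Lemma~\ref{lem:tight}(iii). By~(F2), there is a set~$\Xi$ of $O(1)$~nodes such that many members avoid~$\Xi$ and have pairwise distance greater than~$20$ in~$\Gamma(N)-\Xi$. Let $A_i\subseteq B_i$ be the subgraphs of~$N$ corresponding to the balls of radius $5$ and~$10$ around the $i$-th such member in~$\Gamma(N)-\Xi$. The~$B_i$ are disjoint and connected, and each~$A_i$ meets both $K$ and~$\partial$.

Cut~$\partial$ open at a point. The intervals spanned by the sets~$A_i\cap\partial$ are nested or disjoint. After keeping many indices and ordering them, we are in one of two cases. A \emph{rope} is a path from~$K$ to~$\partial$ with no inner node in either.
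\begin{compactenum}[(a)]
\item The intervals are disjoint. Choose a rope along each half. These ropes form one family.
\item The intervals are nested. Choose in~$A_i$ a path with at most eight hinges and no inner node on~$\partial$ whose ends lie to the left and to the right of the next interval. Except for the first and last index, which we drop, this path separates $A_{i-1}$ from~$A_{i+1}$ and therefore meets~$K$. So it contains a left and a right rope. These form two families.
\end{compactenum}
Put $T_i:=A_i$ in case~(a) and $T_i:=B_i$ in case~(b). Except for the first and last index, each node of~$T_i$ on~$\partial$ lies between the ends of ropes $i-1$ and~$i+1$ of one family. This remains true on passing to a subsequence.

We show that no $\gamma$~indices have their ropes tied in every family. This proves the lemma in case~(a). In case~(b), color each set of $\gamma$~indices according to whether its left ropes can be tied. By Ramsey's theorem, many left ropes or many right ropes are then spread.

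\emph{Tied ropes are cut off.}
Suppose that $Y$ ties the left and $Y'$ the right ropes of $\gamma$~indices, where $|Y|\ge|Y'|$ by symmetry. In case~(a), let~$Y'=Y$. In case~(b), if $Y'$ meets at least half of the left ropes, keep these indices and replace~$Y$ by~$Y'$. Otherwise, keep the indices whose left ropes avoid~$Y'$. In all cases, at least $\gamma/2$~indices remain. Each has a rope whose initial part before~$Y\cup Y'$, its \emph{stub}, contains at least $|Y|/100-17$ dual edges. Moreover, $Y$ meets all remaining ropes of one family and $Y'$ all of the other. We claim that, for all but $O(1)$ remaining indices~$i$,
\begin{equation}\label{eq:block}
\text{every path in~$T_i$ from~$K$ to~$\partial$ meets~$Y\cup Y'$.}
\end{equation}
It suffices to consider a rope in~$T_i$. Say it ends between ropes $i-1$ and~$i+1$ of the family met by~$Y$. Contract $K$ and~$Y$ to points. The ropes of this family, up to their first nodes in~$Y$, become parallel paths that divide the sphere into regions. The given rope avoids ropes $i\pm1$, so it starts in the union of the two regions next to rope~$i$. To reach~$\partial$, it must meet~$Y$, unless this union contains the exterior of the disc. That happens for at most two indices per family. This proves~\eqref{eq:block}.

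\emph{A cheaper plan.}
The network $N^+:=N\cup Y\cup Y'$ is a plan. Choose a plan in~$N^+$ with the fewest hinges. Let $N'$ be the component of~$\partial$ after deleting all other hinges from~$N^+$. Then $N'$ is a tight plan.

Delete all hinges and the nodes of~$Y\cup Y'$ from~$N$, and let $P_i$ be the union of the components meeting stub~$i$. If \eqref{eq:block} holds for~$i$, then $P_i$ avoids~$\partial$. Let $u\notin\Xi$ be a hinge of~$N'$ adjacent to~$P_i$. Then $u\in T_i$, and $u$ is not a terminal by~\eqref{eq:block}. Both halves of a chord of~$N'$ through~$u$ meet $Y$, $Y'$, or~$\Xi$, since otherwise they would stay in~$T_i$ and violate~\eqref{eq:block}. These sets occupy $O(1)$~nodes of~$\Gamma(N')$. By Lemma~\ref{lem:tight}(iii), there are $O(1)$ such hinges~$u$ in total.

Thus, for all but $O(1)$~indices, the components of~$P_i$ that lie in~$N'$ attach only to $Y$, $Y'$, and hinges in~$\Xi$. Classify these components by which of these $O(1)$~objects they touch. Keep one component per class, and map the others into it and the objects it touches. By Lemma~\ref{lem:transfer}, this gives a plan avoiding the dual edges of all but $O(1)$~stubs. Its cost exceeds that of~$N$ by at most
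\[
2|Y|-(\gamma/2-O(1))\,(|Y|/100-17).
\]
Since $|Y|\ge\gamma-1$ and $\gamma$ is large, this is negative, a contradiction.
\end{proof}

\subsection{Hitting all spiders}\label{sec:hit}

Put $\eta:=1/2000$ and $m:=8(\gamma+2)/\eta$. A \emph{track} is a walk in~$R$ whose inner nodes are face nodes. Let $M$ be a set of nodes. An \emph{$M$-spider} of a connected subgraph~$Q$ of~$R$ consists of $m$~spread paths from~$Q$ to~$M$, each a track of length at most~$k+2$. The paths are its \emph{legs} and their last nodes are its \emph{feet}. This notion does not depend on the context. A spider of~$Q$ is also one of every connected supergraph of~$Q$.

\begin{proposition}\label{prop:hit}
Given a small node set~$M$, one can compute in polynomial time a small set~$M'\supseteq M$ such that, with high probability, no connected subgraph of~$R-M'$ has an $M$-spider.
\end{proposition}

\noindent
We do not know how to recognize subgraphs that have spiders. The next lemma makes this unnecessary.

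\begin{lemma}\label{lem:process}
Given $\nu$ disjoint connected subgraphs of~$R$, called \emph{regions}, one can sample in polynomial time a list of $O(k\log(k+2))$ regions that contains any fixed region with an $M$-spider with probability at least $\nu^{-1/2}(k+|M|)^{-O(1)}$.
\end{lemma}

\begin{proof}
For the analysis, fix a region~$Q_0$ and one of its spiders. All guesses below are uniformly random.

Form a set~$\Q$ by keeping each region with probability $1/(2m(k+3))$, and guess the feet. With probability $(k+|M|)^{-O(1)}$, the feet are correct, $Q_0\in\Q$, and no other region in~$\Q$ meets a leg. Assume this.

For each leg~$i$, we maintain a number~$r_i$ and a path~$Y_i$ of length at most~$r_i$. Initially, $r_i=k+2$ and $Y_i$ is the foot. An \emph{update} at least halves some~$r_i$ and replaces~$Y_i$ by a shortest path of dual edges. The state is \emph{correct} if $Q_0\in\Q$ and each leg~$i$ meets~$Y_i$ within its first $r_i$~edges. We stop if some~$r_i$ drops below one, so there are $O(\log(k+2))$ updates. We also stop if $|\Q|\le8$, and then list all of~$\Q$.

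\emph{Preparing an update.}
Renumber so that $r_1\le\dots\le r_m$. Put $L:=r_{m/2}$ and choose a node~$a$ of~$Y_1$. If some~$Y_i$ has an edge, then an update has occurred and $a$ is a face node. The nodes of~$Y_i$ reachable from~$a$ by tracks of length at most~$2r_1$ then lie on a subpath of length at most~$4r_1$. In any case, we can thus partition the nodes of each~$Y_i$ into $O(1)$~subpaths, each of which has length at most~$r_1/m$ or contains no such node. Guess a subpath~$Z_i$ that leg~$i$ meets within $r_i$~edges. Let $\Lambda_i$ be the leg up to its first node in~$Z_i$.

Grow a tree of shortest tracks from~$a$ to depth~$2r_1$. It reaches~$Q_0$. Discard the regions that it does not reach. For $Q\in\Q$, the \emph{slit}~$s_Q$ is the tree path to a nearest node of~$Q$, its \emph{tip}. Fix a corner at~$a$, and order the regions by the left-to-right preorder of their tips, starting from this corner. Draw a curve from this corner closely along the left side of~$s_Q$, ending beside the tip.

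For a walk~$W$, let $x(W)\in\mathbb F_2^{\Q}$ record the parities of its crossings with these curves. For $x\in\mathbb F_2^{\Q}$, let $\|x\|$ be the smaller of the fractions of zeros and of ones in~$x$. This satisfies the triangle inequality. Let $y_Q$ be the indicator vector of the regions after~$Q$. We use three facts.
\begin{compactenum}[(1)]
\item The vector~$x(W)$ vanishes at every region whose slit avoids~$W$.
\item The vectors $x(s_Q)$ and~$y_Q$ agree at every region whose slit avoids~$Q$. Indeed, $s_Q$ then crosses the curve of that region exactly if it branches off to the left.
\item A closed walk~$W$ colors the rest of the plane with two colors by crossing parity. Up to exchanging the colors, $x(W)$ records the colors of the ends of the curves.
\end{compactenum}

Fix a spanning tree in each region, and a shortest track for each pair of nodes joined by a track. Call these tracks, the slits, the subpaths of the~$Y_i$, and single edges \emph{straight}. A \emph{frame} of length~$\ell\le7L$ is a closed walk made of at most five straight paths of total length~$\ell$ and at most two paths in spanning trees of regions in~$\Q$. There are polynomially many frames. A frame~$F$ is \emph{heavy} if $\|x(F)\|>\eta(\ell/L)^2$.

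Depending on whether a heavy frame exists, we define below a set of \emph{served} regions and a random update. Let $\varphi>0$ be the fraction of~$\Q$ that is served. With probability~$\varphi/2$, perform the update and prepare the next one. Otherwise, \emph{skip}: delete the served regions from~$\Q$ and repeat the case distinction with the same $a$ and~$Z_i$.

\emph{Case 1: there is a heavy frame~$F$, of length~$\ell$.}
Choose a color of~$F$ such that at least~$m/4$ of the legs $i>m/2$ have feet not of this color. Serve the regions whose curves end in this color. By~(3), $\varphi>\eta(\ell/L)^2$. For the update, list the $O(k)$~regions meeting~$F$. Remove the vertex nodes from the straight paths of~$F$ and cover the rest by $O(1)$~subpaths of length at most~$\ell/100$. Guess a leg~$i>m/2$ and one of these subpaths as the new~$Y_i$. Put $r_i:=\ell/100$.

Suppose that $Q_0$ is served but not listed. Then it has the chosen color, so at least $m/4$~legs $i>m/2$ meet~$F$. They avoid the other regions. Hence, $m/20-2\ge\gamma$ of them meet the same straight path in face nodes. Since the legs are spread, some guess yields a correct state. Moreover, $\ell\ge\gamma-1$, so the new~$r_i$ is at least one.

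\emph{Case 2: no frame is heavy.}
For each $i\le m/2$, choose, if possible, a walk~$W_i$ from~$a$ to~$Z_i$ of the following form: the slit of a region in~$\Q$, a tree path in that region, and a straight path of length at most~$L$. Call a region~$Q$ \emph{$i$-exceptional} if $W_i$ exists and $\|y_Q+x(W_i)\|\le62\eta$. Two such regions are at most $124\eta|\Q|$ apart in the cyclic order. So there are at most $248\eta|\Q|+1\le|\Q|/4$ of them. Serve the regions that are exceptional for at most $m/4$~indices. Then~$\varphi\ge1/2$.

For the update, list the regions that meet some~$Z_i$ or at least an $\eta/8$ fraction of the slits. There are $O(k)$ of them. Pick a random slit. Consider this slit and all~$Z_i$ of length at most~$r_1/m$, remove their vertex nodes, and cover the rest by $O(1)$~subpaths of length at most~$3r_1/100$. Guess a leg~$i$ and one of these subpaths as the new~$Y_i$. Put $r_i:=3r_1/100$.

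Suppose that $Q_0$ is served but not listed. Let $i\le m/2$ be an index for which it is not exceptional. We claim that $\Lambda_i\cup Z_i$ meets at least an $\eta$ fraction of the slits.

Let $\Lambda'$ be the fixed shortest track between the ends of~$\Lambda_i$. Bisect~$\Lambda_i$ recursively and compare each part with its fixed shortest track. This writes $\Lambda_i+\Lambda'$, modulo two, as a sum of frames, with one frame of length at most~$2\ell$ for each part of length~$\ell$. The squares of their lengths sum to at most~$10L^2$. Hence, $\|x(\Lambda_i)+x(\Lambda')\|\le10\eta$. The walk~$W_i$ exists, as $Q_0$ provides a candidate. The slit~$s_{Q_0}$, a tree path in~$Q_0$, the path~$\Lambda'$, a subpath of~$Z_i$, and~$W_i$ form a frame~$F$, and $\|x(F)\|\le49\eta$. By~(1) and~(2), replacing $x(s_{Q_0})$ by~$y_{Q_0}$ and dropping the tree path in~$Q_0$ each change this value by at most~$\eta$. If the claim were false, the same would hold for dropping $\Lambda_i$ together with the subpath of~$Z_i$. We would get $\|y_{Q_0}+x(W_i)\|\le62\eta$, a contradiction.

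The claim applies to at least $m/4$ of the $m/2$~indices. With probability at least~$\eta/4$, the random slit therefore meets $\Lambda_i\cup Z_i$ for at least $\eta m/8=\gamma+2$ indices. With probability at least~$\eta/8$, it also avoids~$Q_0$. At most two of these indices are due to vertex nodes of the slit. Every~$Z_i$ that meets a slit has length at most~$r_1/m$. So the face nodes of the slit and the~$Z_i$ meeting them span a dual tree with at most $3r_1$~edges that avoids~$Q_0$ and meets $\gamma$~legs. Since the legs are spread, some guess yields a correct state, again with~$r_i\ge1$.

\emph{Success probability.}
Consider the runs that, until $Q_0$ is listed, skip exactly when $Q_0$ is not served and keep the state correct. They all list~$Q_0$. A skip has probability $1-\varphi/2\ge\sqrt{1-\varphi}$ and multiplies~$|\Q|$ by~$1-\varphi$. So all skips together contribute a factor of at least~$\nu^{-1/2}$. An update that multiplies some~$r_i$ by~$\rho\le1/2$ has, including its preparation, probability $\Omega(\rho^2)\ge\rho^{O(1)}$. The product of all these~$\rho$ is at least~$(k+2)^{-m}$. The bound follows.
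\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hit}]
Repeating Lemma~\ref{lem:process} reduces $\nu$~regions to $s\sqrt\nu$ regions for some small~$s$. With high probability, it keeps all that have an $M$-spider. By iterating, we reduce any number of regions to at most~$4s^2$.

Start with $M':=M$ and the components of~$R-M$ as regions. Reduce their number as above. In each remaining region, add to~$M'$ a set of $O(k)$~nodes whose removal leaves components of at most half its size. Such a set is found in a tree decomposition of~$R$. Continue with these components as regions. After $O(\log n)$~rounds, no region is left. Every component of~$R-M'$ has then been discarded and, with high probability, has no $M$-spider.
\end{proof}

\subsection{The weighted replacement}\label{sec:gadget}

Let $M_0:=V(\partial)$. For $0\le t\le9$, obtain $M_{t+1}$ from~$M_t$ by Proposition~\ref{prop:hit}. Assume that all ten applications succeed.

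\begin{lemma}\label{lem:simple}
For every context and every optimal plan~$N$, each component of~$N-M_{10}$ has $O(1)$~hinges and $O(1)$~edges to~$M_{10}$.
\end{lemma}

\begin{proof}
Suppose that a component~$K$ of~$N-M_9$ has enough hinges for Lemma~\ref{lem:ropes} to give $9m$~spread paths. On such a path, let $z_t$ be the first node in~$M_t$. For some~$t\le8$, the part from~$z_{t+1}$ up to, but excluding,~$z_t$ has no hinge. Take $m$~paths with the same~$t$. Add their parts before~$z_{t+1}$ to~$K$. This gives a connected subgraph of~$R-M_{t+1}$. The continuations of the paths to~$z_t$ form an $M_t$-spider of it, a contradiction. So the components of~$N-M_9$ have $O(1)$~hinges.

Now suppose that a component of~$N-M_{10}$ has many edges to~$M_{10}$. By Lemma~\ref{lem:minimal}(ii), it is a union of $O(1)$~trees with at most one hinge each. One such tree~$B$ is incident with many of these edges. Extend each of them, without backtracking, until it reaches a hinge or a node of~$M_9$. By Lemma~\ref{lem:minimal}, this yields paths that do not return to~$B$ and share only first nodes and final hinges. Only $O(1)$ of them end at any one hinge. By the first paragraph, $m$ of them end at distinct nodes of~$M_9$.

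These paths are spread. Indeed, suppose that $Y$ ties $\gamma$ of them. By Observation~\ref{obs:parallel}, $N\cup Y$ has a cycle with at most one hinge that encloses $\gamma-2$ of them up to~$Y$. Map everything inside this cycle into the cycle, sending no new point to the hinge. By Lemma~\ref{lem:transfer}, this gives a plan, and the cost drops by at least $(\gamma-2)(|Y|/100-1)-|Y|>0$. Thus, $B$ has an $M_9$-spider, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:disc}]
Consider a component as in Lemma~\ref{lem:simple}, together with its edges to~$M_{10}$. By Lemma~\ref{lem:minimal}, it consists of $O(1)$~radial edges and $O(1)$~paths of dual edges that meet only at their ends. Replace each path by one edge weighted with its length. The resulting \emph{pattern} has constant size and weights at most~$k$. Each of its nodes is labeled as a vertex node, as a face node, or with an element of~$M_{10}$. The number of possible patterns is small.

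For each pattern, try all ways of mapping its nodes into~$R$ according to their labels. Look for a map that sends radial edges to radial edges and each weighted edge to a walk of dual edges no longer than its weight. Mark the image of one such map, if there is one. Also mark~$\partial$ and one edge between any two adjacent nodes of~$M_{10}$. Let $R'$ be the marked component containing~$\partial$. It is small. By Lemma~\ref{lem:transfer}, every optimal plan can be mapped to a plan in~$R'$ of no greater cost.

Subdivide each dual edge of~$R'$ and the edge of~$D$ it crosses by a common new vertex. Treat the new vertices as vertex nodes, and fill the faces of~$R'$ by Construction~\ref{con:wheel}. Let $D'$ be the graph so drawn. Its edges at new vertices get weight one, and all others get weight~$k+1$.

If $N\subseteq R'$ is a plan, then deleting the new vertices on~$N$ from~$D'$ leaves a graph respecting~$N$. Each of them has degree two, so deleting one of its edges has the same effect on planarity. By Lemma~\ref{lem:cost}, every solution of size at most~$k$ in~$D$ thus gives one in~$D'$ that is no larger.

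Conversely, take a minimal solution of size at most~$k$ in~$D'$. It contains only edges of weight one. Embed the remaining graph. Each wheel triangle has at most one port. So a port edge drawn inside a triangle is a cut edge, and the part behind it can be moved outside the rim. Replace each wheel by the part of~$D$ in the corresponding face of~$R'$, and contract the surviving port edges. This shows that the corresponding edges of~$D$ are a solution.

Both arguments apply to the context without its own deleted edges. Hence, $D$ and~$D'$ are equivalent.
\end{proof}

\section{General graphs}\label{sec:general}

In this section, we prove our main result.

\begin{theorem}\label{thm:main}
\EP{} has a randomized polynomial kernel that does not increase~$k$.
\end{theorem}

\noindent
We first shorten long sequences of nested cycles. This allows us to cut planar graphs into few discs, and then to cut arbitrary instances into few planar graphs.

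\subsection{Shortening tubes}

\begin{definition}[tube]
A \emph{tube} in a plane graph~$D$ with terminals is a sequence of nested cycles $C_1,\dots,C_\ell$ with a set~$V_0$ of at most one vertex such that any two cycles intersect exactly in~$V_0$, and no terminal outside~$V_0$ lies on or between $C_1$ and~$C_\ell$. We write $D[i,j]$ for the part of~$D$ on and between $C_i$ and~$C_j$.
\end{definition}

\begin{lemma}\label{lem:tube}
There is an $\ell_0\le(k+\log n)^{O(1)}$ such that, given a tube of length~$\ell_0$ in~$D$, one can compute in polynomial time a graph with fewer edges that is equivalent to~$D$ with high probability.
\end{lemma}

\begin{proof}
A component of~$D-V_0$ without terminals can be deleted. If the tube meets no such component, then at most one pair of consecutive cycles is disconnected in~$D-V_0$. After dropping half of the tube, there is no such pair.

Let $b$ exceed by six the size bound of Theorem~\ref{thm:disc} for four terminals. Call $D[i,i+b]$ a \emph{barrier} if it becomes nonplanar when we contract $C_i-V_0$ and $C_{i+b}-V_0$ and join the two resulting vertices.

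Suppose that some $D[i,i+b]$ is not a barrier. Then $D[i,i+2]$ has no three internally disjoint paths between $C_i-V_0$ and~$C_{i+2}-V_0$. Indeed, $C_{i+1}$ would connect them pairwise, and with the added edge we would get a $K_5$~minor. So there is a minimal separator of at most two vertices between these two sets, and it contains~$V_0$. The same holds at the other end. Let $P$ be the bridge of the two separators that contains the middle cycles. It has at most four attachments. The two outer sides and the added edge form a connected graph adjacent to all of them. So $P$ can be drawn as a disc graph with these terminals, and Theorem~\ref{thm:disc} shrinks it.

Now suppose that all $D[i,i+b]$ are barriers. Choose $k+1$ disjoint parts $D[i-b-1,i]$ at the start of the tube and $k+1$ disjoint parts $D[j,j+1]$ at its end. For each pair~$(i,j)$, mark a minimum edge cut between $C_i$ and~$C_j$ in~$D[i,j]-V_0$ if it has size at most~$k$. For large enough~$\ell_0$, there is an unmarked edge~$e$ that avoids~$V_0$ and lies strictly between the two groups of parts. We show that $D/e$ is equivalent to~$D$.

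Let $S$ be a solution of size at most~$k$ for $H\cup D$ or for~$H\cup(D/e)$. It misses one part $D[i-b-1,i]$ and one part~$D[j,j+1]$. Let $I$ be everything strictly between $C_i$ and~$C_j$, and let $G_0$ be the planar graph that remains after deleting $S$ and~$I$. Every bridge of~$C_i$ in~$G_0$ with at least two attachments contains exactly one bridge of~$C_i$ in~$D[i-1,i]$ and has the same attachments. So no two of these bridges overlap, and $C_i$ can be made a face boundary. The same applies to~$C_j$, also after a graph has been drawn into that face.

If $G_0-V_0$ has no path from~$C_i$ to~$C_j$, then $G_0$ splits into two graphs that share only~$V_0$. We draw them on the two sides of~$D[i,j]$. Hence, $S\setminus I$ is a solution for both graphs.

Otherwise, $S\cap I$ separates $C_i$ from~$C_j$ in~$D[i,j]-V_0$. If it did not, the end cycles of the intact barrier~$D[i-b-1,i-1]$ would be joined by a path outside the barrier. So the marked cut~$S'$ for~$(i,j)$ exists and $|S'|\le|S\cap I|$. It leaves two parts of~$I$, which can be drawn into the faces bounded by $C_i$ and~$C_j$. As $e\notin S'$, the set $(S\setminus I)\cup S'$ is a solution for both graphs.
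\end{proof}

\subsection{Planar graphs with terminals}

\begin{proposition}\label{prop:planar}
Given a planar graph~$D$ with terminals and~$k$, one can compute in polynomial time a graph of small size that is equivalent to~$D$ with high probability.
\end{proposition}

\begin{proof}
As before, we may assume that $D$ is connected and has at least two terminals. Embed it, and let $J$ be its graph of vertex nodes, face nodes, and radial edges. For every set~$V_0$ of at most one vertex, $J-V_0$ is connected.

Suppose that two faces $x,y$ are far apart in~$J-V_0$. For each~$i$ with $2i$ below their distance, the boundary of the union of the faces within distance~$2i$ of~$x$ contains a cycle separating $x$ from~$y$. Its vertices outside~$V_0$ have distance exactly~$2i+1$ from~$x$. So these cycles are nested and disjoint outside~$V_0$. Half of them contain~$V_0$ or half avoid it, and the terminals cut this half into at most $q+1$~tubes. If one has length~$\ell_0$, apply Lemma~\ref{lem:tube} and start again. Equivalence preserves planarity. Eventually, all graphs~$J-V_0$ have diameter~$O(q\ell_0)$.

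Connect the terminals by shortest paths to a small subgraph~$J'\subseteq J$. While a vertex node~$v$ is a cut node of~$J'$, add a shortest path in~$J-v$ between two components of~$J'-v$. Each step decreases the number of blocks, so $J'$ stays small. In the end, no face boundary of~$J'$ visits a vertex node twice. The part of~$D$ in each face is thus a disc graph whose terminals are the vertex nodes on its boundary. Apply Theorem~\ref{thm:disc} to each of them.
\end{proof}

\subsection{The problem kernel}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $(G,k)$ have size~$n$. A yes-instance can be made planar by deleting $k$~vertices. By~(F4), we find a set~$X$ of $O(k^2)$~vertices such that $G-X$ is planar, or answer no.

We first reduce the treewidth. By~(F1), either $G-X$ has a tree decomposition of small width, or one of its components contains a wall with $(2k+1)|X|+1$ subwalls along the diagonal, each having more than $\ell_0$ nested cycles. Give each subwall its own band of rows and its own band of columns, both slightly wider than the subwall. Embed the component so that the subwalls bound disjoint discs.

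If one disc contains no neighbor of~$X$, we apply Lemma~\ref{lem:tube} to its content and start again. Otherwise, some~$x\in X$ has neighbors in $2k+2$~discs. Any $k$~edges leave two of these discs intact, together with their bands and their edges to~$x$. The rows and columns of these bands form a wall. A path through~$x$ joins two inner vertices of this wall that share no face, which gives a nonplanar graph. So we answer no.

Now $G$ has a tree decomposition of small width. Make it rooted and binary, and assign each edge to a leaf of its own. Repeatedly choose a lowest node whose remaining edges form a nonplanar graph, and set aside the two planar edge sets of its children. If this happens $k+1$~times, then $G$ has $k+1$ edge-disjoint nonplanar subgraphs, and we answer no. Otherwise, $G$ is an edge-disjoint union of at most $2k+1$ planar graphs. Their shared vertices lie in the bags of the chosen nodes. Declare these vertices terminals and apply Proposition~\ref{prop:planar} to each part. Then remove the weights by Observation~\ref{obs:weights}.

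This takes polynomially many randomized steps. So, with probability at least $1-1/n$, we obtain an equivalent instance of size $(k+\log n)^{O(1)}$ with the same~$k$. If a random failure makes a later step impossible, we answer no. Repeat the whole procedure as long as it halves the size and the size is at least six. The failure probabilities sum to at most~$1/3$. The final size~$n$ satisfies $n\le(k+\log n)^{O(1)}$, and hence $n\le k^{O(1)}$.
\end{proof}

\section{Conclusion}

We have shown that \EP{} has a randomized polynomial kernel. The degree of the polynomial depends on Ramsey-type constants, and we have not tried to optimize it. A kernel of moderate degree remains to be found.

Randomness enters in~(F4) and in Lemma~\ref{lem:process}, and we leave open whether it can be avoided. It would also be interesting to extend the result to edge deletion to bounded genus. This would require a replacement for Lemma~\ref{lem:transfer}, which rests on the Hanani--Tutte theorem in the plane.

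\end{document}
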